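\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{\sc Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The one-component plasma beyond $\beta=2$]{Uniform spectral gap and exponential
decay of correlations for the two-dimensional one-component plasma beyond $\beta=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fluid phase of the two-dimensional one-component plasma does not end at
the determinantal point $\beta=2$. There is an absolute constant $\beta_*>2$ such that, for
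$2\le\beta\le\beta_*$, the plasma on the sphere satisfies a spectral gap inequality and all
its correlations decay exponentially, uniformly in the number of particles. Consequently,
the specific heat is bounded and the local statistics are Lipschitz in $\beta$. The spectral
gap inequality also holds in the plane with quadratic confinement. For $\beta>2$ the complex
Hessian of the interaction is unbounded below at collisions. We absorb it in the
Bochner--Kodaira identity by means of a many-particle Hardy inequality.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\textbf{1.}~This paper is about correlations in the two-dimensional one-component plasma, a
system of $N$ equal charges in a uniform neutralizing background. On a round sphere $S$ its
Gibbs measure at inverse temperature $\beta$ is
\begin{equation}\label{ocp}
 d\mu=\frac1{Z_N(\beta)}\prod_{1\le i<k\le N}|x_i-x_k|^{\beta}\,dx_1\cdots dx_N,
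\end{equation}
where $|x-y|$ is the chordal distance and $dx$ is the area element. At $\beta=2$ the
particles form a determinantal process with Gaussian decay of correlations \cite{J,Ca}.
Simulations indicate that the plasma is a fluid up to $\beta\approx140$, where it freezes
\cite{CLWH}.

The existence of a fluid phase was proved recently by Boursier and Lebl\'e \cite{BL}. Their
argument rests on H\"ormander's $\db$ estimate, and the weight to which they apply it is
plurisubharmonic only for $\beta\le2$. The value $2$ is also physically distinguished.
According to Jancovici's first-order expansion \cite{J}, it is where the pair correlation
changes from monotone to oscillating. As far as we know, it has been open whether the fluid
phase continues through this point, and no decay of correlations uniform in $N$ was known for
any $2<\beta<4$.

We prove that the fluid phase does continue, to an interval $2\le\beta\le\beta_*$. The
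constant $\beta_*>2$ is absolute. We have not computed it, and the value that the proof gives
is close to $2$. Thus the conjectured range up to freezing remains open.

\medskip

\textbf{2.}~Throughout, we write
\[
 \beta=2(1+\nu),\qquad \nu\ge0.
\]
To treat the sphere and the plane together, we allow an additional charge at a fixed point
$x_\infty\in S$. Given integers $N\ge2$ and $K\ge0$, let $\mu_K$ be the probability measure
on $S^N$ with density proportional to
\[
 \prod_{i<k}|x_i-x_k|^\beta\prod_i|x_i-x_\infty|^{2K},
\]
so that $\mu_0=\mu$. We fix the radius $R$ of $S$ by
\begin{equation}\label{radius}
 4R^2=(1+\nu)(N-1)+K .
\end{equation}
For $K=0$ the density of particles then tends to $2/(\pi\beta)$, so lengths are measured on
the microscopic scale. Let $z$ be the stereographic coordinate with pole $x_\infty$. Let
$\mathcal P_K$ be the space of symmetric polynomials in $z_1,\dots,z_N$ of degree at most $K$
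in each variable.

\begin{theorem}[Uniform spectral gap inequality]\label{gap}
There are absolute constants $\nu_*>0$ and $C_*$, with $C_*\nu_*\le\frac14$, such that the
following holds. Let $0\le\nu\le\nu_*$ and put $\lambda:=1-C_*\nu$. Then, for all $N\ge2$,
$K\ge0$ and every smooth symmetric $F:S^N\to\mathbb C$,
\begin{equation}\label{gap-ineq}
 \sum_{i=1}^N\int|\db_iF|^2\,d\mu_K\ \ge\ \lambda\inf_{P\in\mathcal P_K}\int|F-P|^2\,d\mu_K .
\end{equation}
In particular, if $F$ is real-valued, then
\begin{equation}\label{poincare}
 \Var_\mu(F)\le\frac1{4\lambda}\int|\nabla F|^2\,d\mu .
\end{equation}
\end{theorem}

We put $\beta_*:=2(1+\nu_*)$. Theorem~\ref{gap} is proved in Sections~\ref{aux}
and~\ref{gap-proof}.

\begin{remark}
A loss linear in $\nu$ is unavoidable. For $0\le\nu<1$ the best constant in
\eqref{gap-ineq}, taken over all $N$ and $K$, is at most $1-\nu$; see Remark~\ref{sharp}.
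So H\"ormander's constant $\lambda=1$ is no longer valid when $\nu>0$, and
\eqref{gap-ineq} degenerates as $\beta\uparrow4$.
\end{remark}

\begin{remark}
Up to normalization, the left-hand side of \eqref{gap-ineq} is the energy, above the lowest
Landau level, of $N$ free anyons with statistics parameter $1+\nu$ in a uniform magnetic
field. Theorem~\ref{gap} shows that the cyclotron gap of fermions survives a small change of
statistics, uniformly in $N$. This is the initial segment of the path along which the
adiabatic principle of Greiter and Wilczek \cite{GW} connects the integer quantum Hall state
to the Laughlin states.
\end{remark}

\medskip

\textbf{3.}~For a Borel set $A\subset S$, let $\mathcal F_A$ be the $\sigma$-algebra
generated by the numbers of particles in Borel subsets of $A$. We denote the geodesic
distance by $d$.

\begin{theorem}[Exponential decay of correlations]\label{mixing}
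Let $2\le\beta\le\beta_*$, $N\ge2$ and $K=0$. For all Borel sets $A,B\subset S$ and all
real-valued $F\in L^2(\mathcal F_A,\mu)$ and $G\in L^2(\mathcal F_B,\mu)$,
\begin{equation}\label{mixing-ineq}
 |\Cov_\mu(F,G)|\le 21\,e^{-d(A,B)}\sqrt{\Var_\mu(F)\Var_\mu(G)} .
\end{equation}
\end{theorem}

There is no regularity assumption on $F$ and $G$, and the bound does not depend on the size
or shape of $A$ and $B$. The following consequences are proved in Section~\ref{cor-proof}.

\begin{corollary}\label{fluid}
Let $2\le\beta\le\beta_*$ and $K=0$.
\begin{enumerate}
\item[(i)] Every local limit of the plasma as $N\to\infty$ is a point process in the plane
that is invariant under rigid motions and satisfies \eqref{mixing-ineq}. In particular, it
has neither translational nor orientational long-range order.
\item[(ii)] Consider \eqref{ocp} on a sphere of fixed radius. Then
\[
 0\le\beta^2\frac{d^2}{d\beta^2}\log Z_N(\beta)\le\frac43N .
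\]
Moreover, if $A$ is a cap of angular radius $r/\sqrt N$ and $F$ is bounded and
$\mathcal F_A$-measurable, then, with an absolute constant $C$,
\[
 \Big|\frac{d}{d\beta}\int F\,d\mu\Big|\le C(1+r)\|F\|_\infty .
\]
\end{enumerate}
\end{corollary}

Letting $K\to\infty$ in Theorem~\ref{gap} gives a Poincar\'e inequality, uniform in $N$, for
the Coulomb gas in the plane with quadratic confinement; see Theorem~\ref{plane}.

\medskip

\textbf{4.}~Several results on the plasma hold at every temperature. They include Gaussian
fluctuations of smooth linear statistics \cite{LSe,BBNY} and hyperuniformity \cite{L}. Such
results do not distinguish a fluid from a crystal.

Poincar\'e inequalities were derived from H\"ormander's estimate \cite{H} for the Ginibre
ensemble by Chafa\"i \cite{Ch} and by Suzuki (see the references in \cite{BKM}), and for
$\beta\le2$ in \cite{BL}. For mean-field temperatures see \cite{R,BM}. As in \cite{Ch,BL},
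we remove the squared Vandermonde determinant from the weight and work with antisymmetric
functions.

The main idea comes from the work of Boutiah, Kinzebulatov and Madou \cite{BKM} on the
attractive logarithmic gas. In dimensions $d\ge3$ they allow the Hessian of the interaction
to be unbounded below, and they control it in the integrated Bochner identity by a
many-particle Hardy inequality \cite{HHLT}. In dimension two, where the Hardy constant
vanishes, they use H\"ormander's estimate instead, since attraction has the favourable sign.
We carry out their Bochner--Hardy argument for the \emph{complex} Hessian, in the case where
its sign is unfavourable.

The obstacle is that the two-particle problem is critical for every $\nu>0$. The factor
$|x_i-x_k|^{2\nu}$ does create a Hardy inequality in dimension two. However, absorbing the
negative curvature with it requires, near a collision, the kinetic energy with coefficient
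exactly one. Only the remainder is small (Lemma~\ref{disc}). This remainder involves the
distance to a third particle, and we control it by a second Hardy inequality, which comes
from antisymmetry (Proposition~\ref{hardy}).

The proof of that inequality rotates a pair of particles about its midpoint, following
Lundholm and Solovej \cite{LS}. Exclusion bounds in terms of nearest neighbours go back to
Dyson and Lenard \cite{DL}, and kinetic energy bounds for smeared fluxes appear in
\cite{GR}. To pass from the gap to Theorem~\ref{mixing} we use a complex version of the
Helffer--Sj\"ostrand representation \cite{HS}, with Agmon weights \cite{A}.

\section{Notation}

\begin{itemize}
\item The letters $c,C$ denote positive absolute constants, which may change from line to
line. They never depend on $N$, $K$, $\nu$ or the regularization parameter $\eps$.

\item $B(x,r)$ is the closed geodesic disc, and $\sigma(r):=R\sin(r/R)$. By \eqref{radius},
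$R\ge\frac12$. Hence the area of $B(x,r)$ is comparable to $r^2$ for $r\le2$.

\item Put $\varphi(z):=\log(1+|z|^2/4R^2)$. The metric of $S$ is $g|dz|^2$ with
$g=e^{-2\varphi}$, and its Laplacian is $\Delta=4g^{-1}\partial_z\partial_{\bar z}$. If $x,y$
have coordinates $z,w$, then
\begin{equation}\label{chord}
 |x-y|^2=|z-w|^2e^{-\varphi(z)-\varphi(w)},\qquad \Delta\varphi=R^{-2}.
\end{equation}

\item Let $v$ be a section of a Hermitian holomorphic line bundle over $S^N$. In a local
holomorphic frame it has a coefficient $\psi$, and $|v|^2=|\psi|^2e^{-\Phi}$. The two parts
of the Chern connection in the variable $x_k$ satisfy
\[
 |\db_kv|^2=\frac{|\psi_{\bar z_k}|^2}{g(z_k)}e^{-\Phi},\qquad
 |D_kv|^2=\frac{|\psi_{z_k}-\Phi_{z_k}\psi|^2}{g(z_k)}e^{-\Phi},
\]
and $|\nabla_kv|^2=2|\db_kv|^2+2|D_kv|^2$. For a real function $F$ we have
$|\db_kF|^2=\frac14|\nabla_kF|^2$.

\item Integrals with no indicated domain are taken over $S^N$ with respect to area, and
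$\|v\|^2:=\int|v|^2$.

\item The curvature matrix is $\Theta_{ik}:=(g(z_i)g(z_k))^{-1/2}\Phi_{z_i\bar z_k}$.
Integration by parts in $x_k$ gives, for Lipschitz $v$,
\begin{equation}\label{commutator}
 \|D_kv\|^2=\|\db_kv\|^2+\int\Theta_{kk}|v|^2 .
\end{equation}
\end{itemize}

\section{Auxiliary estimates used in the proof of Theorem~\ref{gap}}\label{aux}

We first regularize the interaction. Let $0<\eps\le\frac14$. Choose a probability measure
$\varpi_\eps$ on $SO(3)$ that is invariant under conjugation, is supported on rotations of
angle at most $\eps/R$, and has a smooth density bounded by $C(R/\eps)^3$. Put
\[
 \ell_\eps(x,y):=\int\log|x-Ty|\,d\varpi_\eps(T).
\]
Let $h(\cdot,y)$ be $\pi$ times the density of $Ty$ with respect to area, and write
$h_{ik}:=h(x_i,x_k)$. Both $\ell_\eps$ and $h$ are smooth and depend only on $d(x,y)$. Also,
\begin{equation}\label{h}
 0\le h\le C\eps^{-2}\mathbf 1_{\{d(x,y)\le\eps\}},\qquad \int_Sh(x,y)\,dx=\pi,\qquad
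 \Delta_x\ell_\eps=2h-\frac1{2R^2}.
\end{equation}
Integrating the last identity over a disc centred at $y$ gives
\begin{equation}\label{grad-l}
 |\nabla_x\ell_\eps(x,y)|\le 1/\sigma(d(x,y)).
\end{equation}

Let $\mathcal L$ be the line bundle $\mathcal O(N-1+K)^{\boxtimes N}$ over $S^N$. We give it
the smooth metric whose weight in the standard frame is
\begin{equation}\label{Phi}
 \Phi:=(N-1+K)\sum_i\varphi(z_i)-2\nu\sum_{i<k}\ell_\eps(x_i,x_k).
\end{equation}
Permutations of the particles act on $\mathcal L$ by isometries.

\begin{lemma}\label{curvature}
The curvature of $\mathcal L$ satisfies
\[
 \Theta_{kk}=1-\nu\sum_{l\ne k}h_{kl},\qquad |\Theta_{ik}|\le\nu h_{ik}\quad(i\ne k),
\]
and, for every $u\in\mathbb C^N$,
\begin{equation}\label{levi}
 \langle\Theta u,u\rangle\ge\sum_i\Big(1-2\nu\sum_{k\ne i}h_{ik}\Big)|u_i|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $p(z,w):=2\ell_\eps(x,y)+\varphi(z)+\varphi(w)$. By \eqref{radius},
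\[
 \Phi=4R^2\sum_i\varphi(z_i)-\nu\sum_{i<k}p(z_i,z_k).
\]
By \eqref{chord}, the first sum contributes the identity matrix to $\Theta$.

For each rotation $T$, the function $2\log|x-Ty|+\varphi(z)+\varphi(w)$ is the logarithm of
the squared modulus of a polynomial in $(z,w)$. Hence $p$ is plurisubharmonic. By \eqref{h},
both diagonal entries of its $2\times2$ curvature matrix equal $h$. Therefore the
off-diagonal entries have modulus at most $h$, and the eigenvalues are at most $2h$. Summing
over pairs proves the lemma.
\end{proof}

The next lemma concerns one moving particle and one fixed particle.

\begin{lemma}[Critical Hardy inequality in a disc]\label{disc}
There are absolute constants $0<\rho_0\le\frac12$ and $\nu_0>0$ with the following property.
Let $\nu\le\nu_0$ and $2\eps\le\rho\le\rho_0$. Let $v$ be a smooth section of a Hermitian
holomorphic line bundle over $B=B(y,\rho)$ whose curvature is $b-\nu h(\cdot,y)$, where
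$b\in[0,3]$ is constant. Then, with $q(x):=(d(x,y)/\rho)^{1/2}$,
\begin{equation}\label{disc-ineq}
 \nu\int_Bh(x,y)|v|^2dx\le\int_B\Big(1-\frac q4\Big)|\db v|^2dx
 +\frac{C\nu}{\rho^2}\int_B|v|^2dx .
\end{equation}
\end{lemma}

\begin{proof}
1.~Write $r=d(x,y)$, let $\alpha$ be the polar angle about $y$, and put
$\tau:=\log\tan(r/2R)$. Then $e^{\tau+\mathrm i\alpha}$ is a holomorphic coordinate,
$dr/d\tau=\sigma(r)$, and $dx=\sigma^2d\tau\,d\alpha$. Primes denote derivatives in $\tau$.
Define
\[
 a(\tau):=\frac\nu\pi\int_{B(y,r)}h(x,y)\,dx .
\]
By \eqref{h}, we have $0\le a\le\nu$ and $0\le a'=2\nu h\sigma^2\le C\nu$. Also $a'=0$ for
$r\ge\rho/2$.

Let $w>0$ be a radial solution of $w'=2aw$, so that $\frac14\Delta\log w=\nu h$. Let
$\phi_0$ be the radial solution of $\frac14\Delta\phi_0=b$ with $\phi_0(y)=0$. Two weights
with the same curvature differ by a harmonic function. Hence there is a holomorphic frame in
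which $|v|^2=|\psi|^2we^{-\phi_0}$.

For $\rho_0$ small we have $0\le\phi_0\le Cr^2\le q/4$ and $q/3\le q'\le q/2$. In particular,
\[
 \tfrac12\le\kappa:=1-q/2\le(1-q/4)e^{-\phi_0}.
\]
Expand $\psi=\sum_nf_n(\tau)e^{\mathrm in\alpha}$. We have
$\nu h\,dx=\frac12a'd\tau\,d\alpha$ and
$|\db\psi|^2dx=\frac14|\psi_\tau+\mathrm i\psi_\alpha|^2d\tau\,d\alpha$. It therefore
suffices to prove, for each $n$ and $f=f_n$, that
\begin{equation}\label{mode}
 \int_{r\le\rho}2a'|f|^2w\,d\tau\le\int_{r\le\rho}\kappa|f'-nf|^2w\,d\tau
 +C\nu\int_{\rho/2\le r\le\rho}|f|^2w\,d\tau .
\end{equation}

2.~Let $X(\tau)$ be real and Lipschitz. Assume that $X\le0$ at $r=\rho$ and that
$X|f|^2\to0$ as $r\to0$. Then the integral of
\[
 (X|f|^2w)'=\big(X'+2(a+n)X\big)|f|^2w+2X\operatorname{Re}\big(\bar f(f'-nf)\big)w
\]
is nonpositive. Young's inequality gives
\begin{equation}\label{riccati}
 \int_{r\le\rho}Y|f|^2w\,d\tau\le\int_{r\le\rho}\kappa|f'-nf|^2w\,d\tau,\qquad
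 Y:=X'+2(a+n)X-\frac{X^2}\kappa .
\end{equation}

Suppose that $n\le-1$. Then $f$ vanishes at the centre, and we take $X=-\frac12$. This gives
$Y\ge\frac12-\nu\ge2a'$ for small $\nu_0$, and \eqref{mode} follows.

Suppose that $n\ge0$. We take $X=2a(1+q)\zeta$, where $0\le\zeta\le1$, $\zeta=1$ for
$r\le\rho/2$, $\zeta=0$ at $r=\rho$, and $|\zeta'|\le C$. This is admissible because $a\to0$
at the centre. For $r\le\rho/2$,
\[
 X'\ge2a'+\tfrac23aq,\qquad
 2aX-\frac{X^2}\kappa=-6a^2q\,\frac{1+q}\kappa\ge-24\nu aq .
\]
Since $nX\ge0$, we get $Y\ge2a'$ there, provided $\nu_0\le1/36$. For $r\ge\rho/2$ we have
$Y\ge-C\nu$ and $a'=0$. Thus \eqref{riccati} again implies \eqref{mode}.
\end{proof}

\section{Proof of Theorem~\ref{gap}}\label{gap-proof}

\subsection{Many-particle Hardy-type inequalities}

Let $T_i$ be the pull-back to $S^N$ of the holomorphic tangent bundle of the $i$-th factor.
In this subsection $v$ is a smooth section of $\mathcal L\otimes T_1$ that is antisymmetric
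in $x_2,\dots,x_N$. The factor $T_1$ adds $1/(2R^2)\le2$ to $\Theta_{11}$ and leaves the
other entries of $\Theta$ unchanged.

Put
\[
 \chi(x):=\frac1{\cosh\big((d(x,x_1)-1)_+\big)},\qquad\theta:=\chi^2 .
\]
Thus $\theta=1$ on $B(x_1,1)$, the function $\log\theta$ is $2$-Lipschitz, and
$\int_S\theta\,dx\le C$. For $k\ge2$ define $\theta_k:=\theta(x_k)$ and
\[
 d_k:=\min\Big\{1,\min_{l\ne1,k}d(x_k,x_l)\Big\},\qquad
 \omega_k:=\min\Big\{1,\frac{d(x_k,x_1)}{d_k}\Big\}^{1/2},\qquad
 W:=\sum_{k\ge2}\frac{\theta_k}{d_k^2}.
\]
Note that $d_k$ ignores the first particle. The integral $\int W|v|^2$ is finite, because
$v$ vanishes when $x_k=x_l$ with $k>l\ge2$. The discs $B_k:=B(x_k,d_k/2)$ have disjoint
interiors, so
\begin{equation}\label{packing}
 \sum_{k\ge2}\theta_kd_k^2\le C .
\end{equation}

\begin{proposition}\label{hardy}
If $\nu$ is less than a positive absolute constant, then
\begin{equation}\label{hardy-ineq}
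 \int W|v|^2\le C\sum_{k\ge2}\int\theta_k\omega_k|\nabla_kv|^2+C\|v\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $n(x,s)$ be the number of indices $j\ge2$ with $x_j\in B(x,s)$. We will fix absolute
constants $m\ge1$ and $0<\delta\le\frac13$.

1.~Call $k\ge2$ \emph{crowded} if $n(x_k,s)>ms^2/d_k^2$ for some $s\in[d_k,1]$. Put
$\varrho:=\sum_kd_k^{-2}\mathbf 1_{B_k}$, so that $\int_S\theta\varrho^2dx\le CW$. Let
$\mathcal M$ be the Hardy--Littlewood maximal operator over discs of radius at most $2$.
Since $\log\theta$ is Lipschitz, $\mathcal M$ is bounded on $L^2(\theta\,dx)$ by an absolute
constant.

Suppose that $k$ is crowded at the radius $s$, and let $x\in B_k$. Each $x_j\in B(x_k,s)$
with $j\ge2$ has $d_j\le s$. Hence $B_j\subset B(x,2s)$. Also
$\int_{B_j}\varrho\,dx\ge c$. It follows that $\mathcal M\varrho\ge cm\,d_k^{-2}$ on $B_k$.
Therefore
\[
 \sum_{k\text{ crowded}}\frac{\theta_k}{d_k^2}
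 \le\frac C{m^2}\int_S\theta(\mathcal M\varrho)^2dx\le\frac C{m^2}W .
\]
We fix $m$ so large that the right-hand side is at most $W/2$.

2.~For a pair $\{k,l\}\subset\{2,\dots,N\}$, let $o$ be the midpoint of $x_k$ and $x_l$, and
let $r:=d(x_k,x_l)/2$. Call the pair \emph{sparse} if
\begin{equation}\label{sparse}
 2r\le\delta\qquad\text{and}\qquad n(o,s)\le ms^2/r^2\quad\text{for all }s\in[r,\tfrac12].
\end{equation}
If $k$ is not crowded and $d_k\le\delta$, then $k$ and its nearest neighbour among the
particles $2,\dots,N$ form a sparse pair. Indeed, $d_k=2r$ and $B(o,s)\subset B(x_k,2s)$.
The indices with $d_k>\delta$ contribute at most $C\delta^{-4}$ to $W$, by \eqref{packing}.
Together with step 1, this gives
\begin{equation}\label{W-sparse}
 W\le C\sum_{\{k,l\}\text{ sparse}}\frac{\theta(o)}{r^2}+C\delta^{-4}
 \qquad\text{a.e.}
\end{equation}

Each $k$ belongs to at most $9m$ sparse pairs. To see this, take the sparse pair containing
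$k$ with the largest $r$. All partners of $k$ lie in $B(o,3r)$, and \eqref{sparse} applies
with $s=3r$.

3.~Let $\{k,l\}$ be sparse. Rotate $x_k$ and $x_l$ about $o$ through the angle
$t\in[0,\pi]$, keeping all other particles fixed. This flow preserves the measure
$dx_k\,dx_l$, the point $o$, the radius $r$, and condition \eqref{sparse}. At $t=\pi$ the two
particles have been exchanged.

Let $f(t)$ be the coefficient of $v$ in a parallel unit frame along this path. We claim that
\begin{equation}\label{holonomy}
 f(\pi)=-e^{\mathrm i\gamma}f(0),\qquad|\gamma|\le C(\delta^2+m\nu).
\end{equation}
Use the same holomorphic frame near $o$ for both particles. The coefficient $\psi$ of $v$ is
then antisymmetric in $(x_k,x_l)$. Up to an additive constant, the weight is
\[
 \Phi=U(x_k)+U(x_l)-2\nu\ell_\eps(x_k,x_l),\qquad
 \tfrac14\Delta U=1-\frac\nu{4R^2}-\nu\sum_{j\ne k,l}h(\cdot,x_j).
\]
In the normalized frame the connection form is $-\mathrm i\operatorname{Im}\partial\Phi$.
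So the identity in \eqref{holonomy} holds with $\gamma$ equal, up to sign, to
\[
 \frac12\int_0^\pi(\partial_{r_k}+\partial_{r_l})\Phi\;\sigma(r)\,dt,
\]
where $\partial_{r_k},\partial_{r_l}$ are radial derivatives about $o$. By \eqref{grad-l},
the term $\ell_\eps(x_k,x_l)$ contributes $O(\nu)$. The two half-circles make up
$\partial B(o,r)$, so the terms with $U$ contribute $\frac12\int_{B(o,r)}\Delta U\,dx$.
Finally, \eqref{h} and \eqref{sparse} give
\[
 \sum_{j\ne k,l}\int_{B(o,r)}h(x,x_j)\,dx
 \le\pi+C\min\{1,r^2/\eps^2\}\,n(o,r+\eps)\le Cm,
\]
where the term $\pi$ accounts for $j=1$. This proves \eqref{holonomy}. We fix $\delta$ and
restrict $\nu$ so that $|\gamma|\le1$.

4.~Now $|f(0)|\le|f(\pi)-f(0)|$. Hence, at the initial configuration,
\[
 |v|\le r\int_0^\pi\big(|\nabla_kv|+|\nabla_lv|\big)\,dt .
\]
Along the path $d_k\le2r$, so $\omega_k\ge\min\{1,d(x_k,x_1)/2r\}^{1/2}$. For $s>0$, the set
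of $t$ on which $d(x_k,x_1)\le sr$ has length at most $Cs$. Thus
$\int_0^\pi\omega_k^{-1}dt\le C$, and likewise for $l$. By Cauchy--Schwarz,
\[
 \frac{|v|^2}{r^2}\le C\int_0^\pi\big(\omega_k|\nabla_kv|^2+\omega_l|\nabla_lv|^2\big)\,dt .
\]
Multiply this by $\theta(o)$, which is comparable to $\theta_k$ and $\theta_l$. Integrate
over the set $E_{kl}$ of configurations in which the pair is sparse. By invariance under the
flow,
\[
 \int_{E_{kl}}\frac{\theta(o)}{r^2}|v|^2
 \le C\int_{E_{kl}}\big(\theta_k\omega_k|\nabla_kv|^2+\theta_l\omega_l|\nabla_lv|^2\big).
\]
Sum over pairs, using the multiplicity bound from step 2, and apply \eqref{W-sparse}. This
gives \eqref{hardy-ineq}.
\end{proof}

We can now bound the negative term in \eqref{levi}. It is essential that the coefficient of
the kinetic energy below is exactly one. The additional term $4\eps^2$ is needed only in
Section~\ref{mixing-proof}.

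\begin{proposition}\label{contact}
There are absolute constants $\nu_*>0$ and $C_*$ such that, for $0\le\nu\le\nu_*$,
\begin{equation}\label{contact-ineq}
 (2+4\eps^2)\,\nu\sum_{k\ge2}\int h_{1k}|v|^2\le\sum_{k=1}^N\|\db_kv\|^2+C_*\nu\|v\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We charge half of each collision to each of the two particles involved. Put
$I:=\int W|v|^2$ and
\[
 Q_1:=\|\db_1v\|^2-\nu\sum_{k\ge2}\int h_{1k}|v|^2,\qquad
 Q:=\sum_{k\ge2}\Big(\|\db_kv\|^2-\nu\int h_{1k}|v|^2\Big).
\]

1.~Fix $x_2,\dots,x_N$. The discs $B(x_k,\rho_0d_k)$ have disjoint interiors. If
$\rho_0d_k\ge2\eps$, then $h(\cdot,x_l)$ vanishes on the $k$-th disc for $l\ne1,k$, and
Lemma~\ref{disc} applies there in the variable $x_1$. Note that $\theta_k=1$ when $x_1$ lies
in that disc. If $\rho_0d_k<2\eps$, then $h_{1k}\le C\theta_kd_k^{-2}$ by \eqref{h}. Summing
over $k$ and integrating in the remaining variables, we obtain
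\begin{equation}\label{Q1}
 Q_1\ge-C_1\nu I .
\end{equation}

2.~Fix $k\ge2$ and all variables except $x_k$. Put
\[
 e_k:=\min\Big\{1,\min_{l\ne1,k}d(x_1,x_l)\Big\},\qquad\rho:=\rho_0e_k .
\]
These numbers do not depend on $x_k$, and $|d_k-e_k|\le d(x_k,x_1)$.

Suppose that $\rho\ge2\eps$. Then $h(\cdot,x_l)$ vanishes on $B(x_1,\rho)$ for $l\ne1,k$, so
Lemma~\ref{disc} applies on this disc in the variable $x_k$. There $\theta_k=1$ and
$\rho\le d_k\le C\rho$, and hence $q\ge\omega_k$. Outside the disc we use $\omega_k\le1$.

Suppose that $\rho<2\eps$. Then $d_k\le C\eps$ on the support of $h_{1k}$, so
$h_{1k}\le C\theta_kd_k^{-2}$.

Integrating and summing over $k$ gives, after increasing $C_1$,
\begin{equation}\label{Q2}
 Q\ge\frac14\sum_{k\ge2}\int\omega_k|\db_kv|^2-C_1\nu I .
\end{equation}

3.~We next recover the derivatives $D_kv$. Write $\chi=\chi(x_k)$. We have
$|\db\chi|\le\frac12\chi\sqrt{1-\chi^2}$, so Cauchy--Schwarz gives
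\[
 |\db_k(\chi v)|^2\le|\db_kv|^2+\tfrac14\theta_k|v|^2,\qquad
 |D_k(\chi v)|^2\ge\tfrac12\theta_k|D_kv|^2-\tfrac14\theta_k|v|^2 .
\]
Apply \eqref{commutator} to $\chi v$. Here $\Theta_{kk}\le1-\nu h_{1k}$, and $\chi=1$ on the
support of $h_{1k}$. Summing over $k$, we get
\begin{equation}\label{Q3}
 Q\ge\frac12\sum_{k\ge2}\int\theta_k|D_kv|^2-\frac32\sum_{k\ge2}\int\theta_k|v|^2 .
\end{equation}

4.~By \eqref{packing} and Cauchy--Schwarz,
$\frac32\sum_k\theta_k\le CW^{1/2}\le tW+C/t$ for every $t>0$. Adding \eqref{Q2} and
\eqref{Q3} therefore yields
\[
 2Q\ge\frac18\sum_{k\ge2}\int\theta_k\omega_k|\nabla_kv|^2-(C_1\nu+t)I-\frac Ct\|v\|^2 .
\]
Apply Proposition~\ref{hardy}, and take $t$ and $\nu_*$ small. We find absolute constants
$c_2,C_2$ such that
\begin{equation}\label{Q4}
 Q\ge c_2I-C_2\|v\|^2 .
\end{equation}

Let $0\le s\le1$. Use \eqref{Q4} for $sQ$, \eqref{Q2} for $(1-s)Q$, and add \eqref{Q1}:
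\[
 Q_1+Q\ge(sc_2-2C_1\nu)I-sC_2\|v\|^2 .
\]
By \eqref{h} and $d_k\le1$, we have $4\eps^2\sum_kh_{1k}\le C_3W$. Choose
$s:=(2C_1+C_3)\nu/c_2$, which is at most $1$ for small $\nu_*$. This proves
\eqref{contact-ineq} with $C_*=(2C_1+C_3)C_2/c_2$.
\end{proof}

We decrease $\nu_*$ so that $C_*\nu_*\le\frac14$. From now on $0\le\nu\le\nu_*$, and so
$\lambda=1-C_*\nu\ge\frac34$.

\subsection{Bochner--Kodaira identity}

Let $u$ be an $\mathcal L$-valued $(0,1)$-form on $S^N$. The metric of $S$ identifies its
component $u_i$ along the $i$-th factor with a section of $\mathcal L\otimes T_i$. The
Bochner--Kodaira identity on the compact K\"ahler manifold $S^N$ (see, for example,
\cite[Section~1.4]{MM}) reads, in our normalization,
\begin{equation}\label{bochner}
 \mathcal E(u):=\|\db u\|^2+\|\db^*u\|^2
 =\sum_{i,k}\|\db_ku_i\|^2+\int\langle\Theta u,u\rangle+\frac1{2R^2}\|u\|^2 .
\end{equation}
The last term is the contribution of the Ricci curvature. By density, \eqref{bochner} holds
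for Lipschitz forms. Put
\[
 \mathcal N(u):=\sum_i\int\Big(1+4\nu\eps^2\sum_{k\ne i}h_{ik}\Big)|u_i|^2\ \ge\ \|u\|^2 .
\]
We call a form antisymmetric if it changes sign under every transposition of the particles.

\begin{proposition}\label{coercive}
Every antisymmetric Lipschitz form $u$ satisfies $\mathcal E(u)\ge\lambda\,\mathcal N(u)$.
\end{proposition}

\begin{proof}
By \eqref{bochner} and \eqref{levi},
\[
 \mathcal E(u)\ge\sum_i\Big(\sum_k\|\db_ku_i\|^2+\|u_i\|^2
 -2\nu\sum_{k\ne i}\int h_{ik}|u_i|^2\Big).
\]
Each $u_i$ is antisymmetric in the variables other than $x_i$. For smooth $u$, apply
Proposition~\ref{contact} to $u_i$, with $x_i$ in the role of $x_1$. The Lipschitz case
follows by density.
\end{proof}

\subsection{Proof of the spectral gap inequality completed}\label{completion}

The holomorphic sections of $\mathcal L$ are the polynomials of degree at most $N-1+K$ in
each variable. The antisymmetric ones are exactly $PV$ with $P\in\mathcal P_K$, where $V$ is
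a constant multiple of $\prod_{i<k}(z_i-z_k)$. We normalize $\|V\|=1$ and let $\mu^\eps$ be
the probability measure with density $|V|^2$, the norm being that of $\mathcal L$.

Let $F$ be smooth and symmetric. The operator $\Box=\db\db^*+\db^*\db$ commutes with
permutations. By Proposition~\ref{coercive}, $\Box\ge\lambda$ on antisymmetric
$(0,1)$-forms. So there is a smooth antisymmetric $u$ with
\begin{equation}\label{solve}
 \Box u=\db(FV).
\end{equation}
The form $\db u$ is both harmonic and exact, hence zero. Thus $\db\db^*u=\db(FV)$. It
follows that $FV-\db^*u=PV$ for some $P\in\mathcal P_K$, and
\[
 \int|F-P|^2d\mu^\eps=\|\db^*u\|^2=\langle\Box^{-1}\db(FV),\db(FV)\rangle
 \le\frac1\lambda\sum_i\int|\db_iF|^2d\mu^\eps .
\]

Now let $\eps\downarrow0$ with $N$ and $K$ fixed. The functions $e^{2\nu\ell_\eps(x,y)}$ are
uniformly bounded and converge to $|x-y|^{2\nu}$ off the diagonal. By \eqref{chord} and
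\eqref{Phi}, the density of $\mu^\eps$ converges a.e.\ to that of $\mu_K$. Since $FV$ and all
$PV$ are smooth sections, dominated convergence applies to the right-hand side and to all
inner products on the finite-dimensional space spanned by $F$ and $\mathcal P_K$. This proves
\eqref{gap-ineq}. For $K=0$ the space $\mathcal P_K$ consists of constants, which gives
\eqref{poincare}. \hfill\qed

\section{Proof of Theorem~\ref{mixing}}\label{mixing-proof}

Put $L:=d(A,B)$. If $L<3$, then \eqref{mixing-ineq} follows from Cauchy--Schwarz, since
$e^3<21$. Assume that $L\ge3$, and let $A_1,B_1$ be the open $1$-neighbourhoods of $A,B$.

\medskip
\noindent\emph{Step 1.} Consider smooth bounded functions of finitely many sums
$\sum_if(x_i)$ with $f\in C_c^\infty(A_1)$. They are dense in $L^2(\mathcal F_{A_1},\mu)$,
and the same holds for $B_1$. We may therefore assume that $F$ and $G$ are smooth and
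symmetric, with
\begin{equation}\label{supports}
 \db_iF=0\ \text{ if }x_i\notin A_1,\qquad\db_iG=0\ \text{ if }x_i\notin B_1 .
\end{equation}
It suffices to prove \eqref{mixing-ineq} for $\mu^\eps$ and then let $\eps\downarrow0$.

Subtract from $F$ and $G$ their $\mu^\eps$-means, and let $u$ solve \eqref{solve} with $G$ in
place of $F$. Since $K=0$, the section $GV-\db^*u$ is a multiple of $V$. It is also
orthogonal to $V$. Hence
\begin{equation}\label{representation}
 \db^*u=GV,\qquad\mathcal E(u)=\Var_{\mu^\eps}(G).
\end{equation}

\medskip
\noindent\emph{Step 2.} Put $\eta_0:=e^{2-L}$ and
\[
 \eta(x):=\big(e^{-(d(x,A)-1)_+}-\eta_0\big)_+ .
\]
Then $\eta=1-\eta_0$ on $A_1$, $\eta=0$ on $B_1$, and $\log(\eta+\eta_0)$ is $1$-Lipschitz.
Write $\eta_i:=\eta(x_i)$, and let $\eta u$ be the form with components $\eta_iu_i$. It is
antisymmetric. Expanding the right-hand side of \eqref{bochner} and using
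$|\Theta_{ik}|\le\nu h_{ik}$, we obtain
\[
 \mathcal E(\eta u)\le\operatorname{Re}\mathcal E(u,\eta^2u)
 +\frac14\sum_i\int|\nabla\eta(x_i)|^2|u_i|^2
 +\frac\nu2\sum_{i\ne k}\int(\eta_i-\eta_k)^2h_{ik}|u_i||u_k| .
\]
The first term vanishes, because $\mathcal E(u,\eta^2u)=\langle\db(GV),\eta^2u\rangle=0$ by
\eqref{supports}. In the last term, symmetry in $i,k$ allows us to replace $|u_i||u_k|$ by
$|u_i|^2$. We have $|\nabla\eta|\le\eta+\eta_0$, and on the support of $h_{ik}$,
\[
 (\eta_i-\eta_k)^2\le(e^\eps-1)^2(\eta_i+\eta_0)^2\le2\eps^2(\eta_i+\eta_0)^2 .
\]
Consequently, by Proposition~\ref{coercive} and $\lambda\ge\frac34$,
\[
 \mathcal E(\eta u)\le\tfrac14\mathcal N\big((\eta+\eta_0)u\big)
 \le\tfrac12\mathcal N(\eta u)+\tfrac12\eta_0^2\mathcal N(u)
 \le\tfrac23\mathcal E(\eta u)+\tfrac23\eta_0^2\mathcal E(u).
\]
Together with \eqref{representation}, this gives
$\mathcal E(\eta u)\le2\eta_0^2\Var_{\mu^\eps}(G)$.

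\medskip
\noindent\emph{Step 3.} By \eqref{representation} and \eqref{supports},
\[
 \Cov_{\mu^\eps}(F,G)=\langle u,\db(FV)\rangle
 =\frac{\langle\eta u,\db(FV)\rangle}{1-\eta_0}
 =\frac{\langle\db^*(\eta u),FV\rangle}{1-\eta_0}.
\]
Since $\|\db^*(\eta u)\|^2\le\mathcal E(\eta u)$ and $\eta_0\le e^{-1}$, we conclude that
\[
 |\Cov_{\mu^\eps}(F,G)|\le\frac{\sqrt2\,e^{2}}{1-e^{-1}}\,e^{-L}
 \sqrt{\Var_{\mu^\eps}(F)\Var_{\mu^\eps}(G)} .
\]
The numerical factor is less than $21$. \hfill\qed

\section{Proof of Corollary~\ref{fluid}}\label{cor-proof}

\noindent\emph{Step 1.} View the configuration in the coordinate $z$. Its intensity is at
most $N/(4\pi R^2)\le C$, so the laws are tight as $N\to\infty$. Every rigid motion of the
plane is a locally uniform limit of isometries of $S$, and $d$ converges locally uniformly
to the Euclidean distance. Hence every limit point is invariant under rigid motions. It
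satisfies \eqref{mixing-ineq} for bounded continuous functions of finitely many sums
$\sum_if(z_i)$, with $f$ continuous and compactly supported. By density, the inequality holds
for open sets $A,B$. Passing to open neighbourhoods gives it for Borel sets. This proves (i).

\medskip
\noindent\emph{Step 2.} The assertions in (ii) do not depend on the radius of the sphere, so
for each $\beta$ we may compute with the radius \eqref{radius}. Put
$H:=-\beta\sum_{i<k}\log|x_i-x_k|$. Away from collisions,
\[
 \sum_i\Delta_iH=\frac{\beta N(N-1)}{2R^2}=4N .
\]
The function $e^{-H}$ is $C^2$, since $\beta\ge2$. Its Laplacian has integral zero, so
$\int|\nabla H|^2d\mu=4N$.

Apply \eqref{poincare} to $-\frac\beta2\sum_{i<k}\log(|x_i-x_k|^2+t)$ and let
$t\downarrow0$. Dominated convergence applies because $|x_i-x_k|^{-2}$ is $\mu$-integrable.
We obtain
\begin{equation}\label{heat}
 \beta^2\frac{d^2}{d\beta^2}\log Z_N(\beta)=\Var_\mu(H)\le\frac N\lambda\le\frac43N .
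\end{equation}

\medskip
\noindent\emph{Step 3.} Let $\bar F:=\int F\circ T\,dT$, where $dT$ is the Haar probability
measure on $SO(3)$. The cap $A$ has geodesic radius at most $Cr$. By Theorem~\ref{mixing},
\[
 \Var_\mu(\bar F)=\int\Cov_\mu(F,F\circ T)\,dT
 \le21\|F\|_\infty^2\int e^{-d(A,TA)}dT\le\frac{C(1+r)^2}N\|F\|_\infty^2 .
\]
Since $H$ and $\mu$ are invariant under rotations,
\[
 \frac d{d\beta}\int F\,d\mu=-\frac1\beta\Cov_\mu(F,H)=-\frac1\beta\Cov_\mu(\bar F,H).
\]
Cauchy--Schwarz and \eqref{heat} complete the proof of (ii). \hfill\qed

\section{Spectral gap inequality in the plane}

Let $\mu_\infty$ be the probability measure on $\mathbb C^N$ with density proportional to
\[
 \prod_{i<k}|z_i-z_k|^\beta\;e^{-\sum_i|z_i|^2}.
\]
For $\beta=2$ this is the Ginibre ensemble. In this section $\nabla$ is the Euclidean
gradient.

\begin{theorem}\label{plane}
Let $2\le\beta\le\beta_*$ and $N\ge2$. For every real-valued symmetric
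$F\in C_c^\infty(\mathbb C^N)$,
\[
 \Var_{\mu_\infty}(F)\le\frac1{2\lambda}\int|\nabla F|^2\,d\mu_\infty .
\]
\end{theorem}

\begin{proof}
Step 1. In the coordinates $z_i$, the density of $\mu_K$ with respect to Lebesgue measure is
proportional to
\begin{equation}\label{affine}
 \prod_{i<k}|z_i-z_k|^\beta\prod_i\Big(1+\frac{|z_i|^2}{4R^2}\Big)^{-4R^2-2}.
\end{equation}
It is invariant under $z\mapsto e^{\mathrm it}z$. We use the rotation argument of \cite{Ch},
in the form given in \cite{BKM}.

Let $P\in\mathcal P_K$, and let $F_0,P_0$ be $F,P$ with their $\mu_K$-means subtracted.
Averaging over rotations shows that $P_0=P-P(0)$ and $\int P_0^2\,d\mu_K=0$. So
$\operatorname{Re}P_0$ and $\operatorname{Im}P_0$ have the same norm in $L^2(\mu_K)$.
Therefore
\[
 \Var_{\mu_K}(F)\le2\int\big((F_0-\operatorname{Re}P_0)^2+(\operatorname{Im}P_0)^2\big)d\mu_K
 \le2\int|F-P|^2d\mu_K .
\]

Step 2. The function $F$ extends by zero to a smooth function on $S^N$. Minimizing over $P$
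and applying Theorem~\ref{gap} gives
\[
 \Var_{\mu_K}(F)\le\frac1{2\lambda}\sum_i\int g(z_i)^{-1}|\nabla_iF|^2\,d\mu_K .
\]
Let $K\to\infty$. Then $R\to\infty$ and $g\to1$ locally uniformly. The function
$(1+t/M)^{-M}$ decreases to $e^{-t}$ as $M\to\infty$. Thus \eqref{affine} converges to the
unnormalized density of $\mu_\infty$, with an integrable majorant for large $K$. The theorem
follows.
\end{proof}

\begin{remark}\label{sharp}
Let $N=2$ and $0\le\nu<1$. Put $t:=(z_1-z_2)/\sqrt2$ and $F:=|t|^{-2\nu}\,\bar t/t$. This
function is symmetric. Under $\mu_\infty$, the variable $t$ has density proportional to
$|t|^{2+2\nu}e^{-|t|^2}$, and so
\[
 \frac{\sum_i\int|\partial_{\bar z_i}F|^2d\mu_\infty}{\int|F|^2d\mu_\infty}
 =\frac{(1-\nu)^2\,\Gamma(1-\nu)}{\Gamma(2-\nu)}=1-\nu .
\]
Radial cutoffs near $t=0$ and near infinity change this ratio by an arbitrarily small amount.
The resulting functions are multiplied by $e^{-2\mathrm is}$ under
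$z\mapsto e^{\mathrm is}z$, so they are orthogonal to $\mathcal P_K$ in $L^2(\mu_K)$. Letting
$K\to\infty$ shows that \eqref{gap-ineq} cannot hold for all $N$ and $K$ with a constant
larger than $1-\nu$.
\end{remark}

\end{document}
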